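\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{question}{Question}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\mt}{\widetilde M}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Fix}{Fix}

\title[A criterion for dynamical coherence]{Partially hyperbolic diffeomorphisms homotopic to the identity in dimension 3:\\ a criterion for dynamical coherence}
\author{Claude}
\date{Autonomous unpublished manuscript}

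\begin{document}

\begin{abstract}
We determine which chain transitive partially hyperbolic diffeomorphisms homotopic to the identity are dynamically coherent, on every closed $3$-manifold whose fundamental group is not virtually solvable. If the manifold has a hyperbolic piece, coherence holds exactly when an iterate is a discretized Anosov flow. On graph manifolds the only obstruction is a periodic orbit homotopic to a multiple of a fiber. We construct both coherent examples with no iterate a discretized Anosov flow and incoherent examples on graph manifolds. We also characterize coherence in every isotopy class on Seifert manifolds. In particular, the stably ergodic Dehn twist examples of Bonatti, Gogolev and Potrie are dynamically coherent.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed $3$-manifold. A diffeomorphism $f$ of $M$ is \emph{partially hyperbolic} when $TM$ is the sum of three continuous $Df$-invariant line bundles $E^s,E^c,E^u$ such that, for some $n>0$ and all $x\in M$,
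\[
\|Df^n|_{E^s(x)}\|<\min\{1,\|Df^n|_{E^c(x)}\|\},\qquad
\max\{1,\|Df^n|_{E^c(x)}\|\}<\|Df^n|_{E^u(x)}\|.
\]
It is \emph{dynamically coherent} when $E^{cs}=E^c\oplus E^s$ and $E^{cu}=E^c\oplus E^u$ are tangent to $f$-invariant foliations. The basic coherent examples are the \emph{discretized Anosov flows}, those of the form $x\mapsto\Phi_{t(x)}(x)$ for a topological Anosov flow $\Phi$ and a continuous function $t>0$.

Barthelm\'e, Fenley, Frankel and Potrie decided when coherence holds on two classes of manifolds.

\begin{theorem}[{\cite[Theorems A and B]{BFFP2}}]\label{t.source}
Let $f\colon M\to M$ be partially hyperbolic.
\begin{enumerate}
\item If $M$ is Seifert fibered and $f$ is homotopic to the identity, then $f$ is dynamically coherent and has an iterate that is a discretized Anosov flow.
\item If $M$ is hyperbolic, then $f$ is dynamically coherent if and only if it has an iterate that is a discretized Anosov flow. Otherwise it is a double translation.
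\end{enumerate}
\end{theorem}

A \emph{double translation} has, up to finite covers and iterates, invariant branching foliations whose two leaf spaces are lines, translated by a lift that commutes with the deck transformations.

The classification has advanced considerably since then. Fenley and Potrie showed that $f$ is a \emph{collapsed Anosov flow} when $M$ is hyperbolic \cite{FP1}, and when $f$ is chain transitive and $\pi_1(M)$ has exponential growth \cite{FP2}. Double translations that have no discretized Anosov flow as an iterate were constructed in the appendix to \cite{BM}.

These results describe $f$ up to a semiconjugacy that may collapse leaves together, so they do not say when $f$ is coherent. As pointed out in \cite[\S2]{BFP}, all known coherent examples modeled on a transitive Anosov flow had an iterate that is a discretized Anosov flow. The anomalous coherent examples of \cite{BPP,BZ} come from non-transitive flows.

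Our criterion involves a variant of the contractible periodic points of \cite{BFFP2}.

\begin{definition}
A point $p$ is a \emph{principal periodic point} of $f$ if, for some $n>0$, we have $f^n(p)=p$ and the fixed subgroup of $f^n_*$ in $\pi_1(M,p)$ is not virtually abelian.
\end{definition}

If $f$ is homotopic to the identity, a periodic orbit traces a loop under the homotopy. The orbit is principal when a multiple of this loop is either contractible or freely homotopic to a multiple of the fiber of a Seifert piece with hyperbolic base.

Recall that $M$ is a \emph{graph manifold} if all pieces of its JSJ decomposition are Seifert fibered. Transitive diffeomorphisms and volume preserving diffeomorphisms are chain transitive.

\begin{thmintro}\label{t.A}
Let $f\colon M\to M$ be a chain transitive partially hyperbolic diffeomorphism homotopic to the identity, with $\pi_1(M)$ not virtually solvable. Then $f$ is dynamically coherent if and only if
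\begin{enumerate}[label=\rm(\roman*)]
\item some iterate of $f$ is a discretized Anosov flow, or
\item $M$ is a graph manifold and $f$ has no principal periodic point.
\end{enumerate}
\end{thmintro}

So for chain transitive maps, one hyperbolic piece is enough for the dichotomy of Theorem~\ref{t.source}(2). The same method extends Theorem~\ref{t.source}(1) to all isotopy classes.

\begin{thmintro}\label{t.B}
Let $f$ be a chain transitive partially hyperbolic diffeomorphism of a Seifert manifold with hyperbolic base, and let $\psi$ be the mapping class induced on the base. Then $f$ is dynamically coherent if and only if $\psi$ has no pseudo-Anosov component and $f$ has no principal periodic point.

Both conditions hold if the base is an orientable surface and a power of $\psi$ is a product of Dehn twists of the same handedness along disjoint curves.
\end{thmintro}

On graph manifolds, each of the two conclusions of Theorem~\ref{t.source}(1) can fail.

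\begin{thmintro}\label{t.C}
There are partially hyperbolic diffeomorphisms $f_1$ and $f_2$, homotopic to the identity on graph manifolds whose fundamental groups are not virtually solvable, such that
\begin{enumerate}[label=\rm(\roman*)]
\item $f_1$ preserves volume and is dynamically coherent, but no iterate of $f_1$ is a discretized Anosov flow;
\item $f_2$ has a principal fixed point and is not dynamically coherent.
\end{enumerate}
\end{thmintro}

The last sentence of Theorem~\ref{t.B} has the following consequence.

\begin{corollary}
The stably ergodic partially hyperbolic diffeomorphisms of unit tangent bundles constructed in \cite{BGP,BGHP} that induce a Dehn twist on the base are dynamically coherent.
\end{corollary}

No iterate of these maps is homotopic to the identity. Hence Pujals' conjecture, and its version for coherent systems due to Hertz, Hertz and Ures (see \cite{CHHU}), fail even if one assumes transitivity and coherence together.

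\section{Outline and discussion}

\noindent\fbox{\begin{minipage}{.97\textwidth}
\textbf{Convention:} The group $\Gamma=\pi_1(M)$ is never virtually solvable.
\end{minipage}}

\subsection{Outline}
A collapsed Anosov flow comes with an Anosov flow $\Phi$, a self orbit equivalence $\beta$, and a map $h$ with $f\circ h=h\circ\beta$. In \S\ref{s.caf} we reduce coherence to the injectivity of $h$.

Two orbits in a weak unstable leaf separate from each other at a definite place. If $h$ does not identify them, the dynamics must eventually carry each of their points past that place. In \S\ref{s.growth} we show that this limits the stretching along orbits:
\begin{itemize}
\item[$(\star)$] If $h$ is injective, then orbit segments grow subexponentially under $\beta$.
\end{itemize}
This excludes pseudo-Anosov components, and double translations on manifolds with a hyperbolic piece.

In the remaining cases $\beta$ behaves like a product of Dehn twists: each piece has a lift of $\beta$ fixing a perfect set of leaves. In \S\ref{s.twist} we prove:
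\begin{itemize}
\item[$(\star\star)$] The map $h$ is injective if and only if none of these lifts fixes a point of $\mt$.
\end{itemize}
Without such fixed points, any merging of leaves spreads from one piece to the next, until a noncompact set of orbits passes through a single point.

Theorems~\ref{t.A} and \ref{t.B} are deduced in \S\ref{s.proofs}, and the examples are built in \S\ref{s.examples}.

\subsection{What remains open}
Unlike Theorem~\ref{t.source}, Theorems~\ref{t.A} and \ref{t.B} assume chain transitivity. It is used only to quote Theorem~\ref{t.FP} from the preprint \cite{FP2}, where an extension of the classification to all partially hyperbolic diffeomorphisms is announced. We also do not show that $f_2$ is chain transitive.

\begin{question}
Can the example in Theorem~\ref{t.C}{\rm(ii)} be made volume preserving?
\end{question}

\subsection{Remarks and references}
The extension of Theorem~\ref{t.source}(2) to manifolds with a hyperbolic piece was anticipated in \cite[\S1.2]{BFFP1}. The incoherence caused by a pseudo-Anosov component is known, without transitivity \cite{BGHP,BFFP3}. The arguments of \cite{BFFP1,BFFP3} use Lefschetz indices, which $(\star)$ avoids. Systems acting quasi-isometrically on a center foliation are classified in \cite{EMP}, in the transitive case.

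The idea that fixed points force fixed leaves to merge comes from \cite{BGHP,BFFP2}. Lengths of freely homotopic orbits, the subject of \S\ref{ss.hyp}, were studied in \cite{BF}, and the bisection argument there is the usual one for divergence in relatively hyperbolic spaces (see \cite{Sisto}). The examples use surgery in the manner of Handel--Thurston and Goodman \cite{HT,Goodman}. Twisting inside wide collars and passing to large covers are ideas from \cite{BGP}.

\section{Collapsed Anosov flows}\label{s.caf}

\subsection{The classification theorem}
A partially hyperbolic diffeomorphism $f$ that is a \emph{strong collapsed Anosov flow} \cite[Definition 2.10]{BFP} comes with the following data: a topological Anosov flow $\Phi$, a homeomorphism $\beta$ taking oriented orbits to oriented orbits, and a continuous map $h$ homotopic to the identity with $f\circ h=h\circ\beta$.

We use the same letters for the lifted flow and for the lift of $h$ that commutes with $\Gamma$. This lift is onto and moves points a bounded distance. Orbits and weak leaves are taken in $\mt$. We have:
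\begin{enumerate}[label=(C\arabic*)]
\item $h$ maps each orbit, locally injectively, onto a $C^1$ curve tangent to $E^c$.
\item $h$ maps each weak stable (resp.\ unstable) leaf onto a properly embedded $C^1$ plane tangent to $E^{cs}$ (resp.\ $E^{cu}$).
\item\label{C3} If $o$ is an orbit in a weak leaf $U$, then $h(o)$ separates $h(U)$ in two, and $h$ maps the two sides of $o$ into the two closed sides of $h(o)$.
\end{enumerate}
The map $h$ is injective on each orbit $o$, because $h(o)$ is transverse to the unstable foliation of a plane. The images of the weak leaves form two invariant branching foliations, whose center leaves are the curves $h(o)$ \cite[Theorem B]{BFP}.

\begin{theorem}[Fenley--Potrie \cite{FP2}]\label{t.FP}
A chain transitive partially hyperbolic diffeomorphism of $M$ is a strong collapsed Anosov flow for a transitive flow $\Phi$. Its invariant branching foliations tangent to $E^{cs}$ and $E^{cu}$ are unique.
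\end{theorem}

A transitive topological Anosov flow is orbit equivalent to a smooth one \cite{Shannon}. The properties above are unaffected by this change, so we take $\Phi$ to be smooth.

Let $G$ be the group of all lifts to $\mt$ of all powers of $\beta$. A lift of $\beta^n$ has \emph{degree} $n$. For each such lift $g$ there is a lift $\bar g$ of $f^n$ with $hg=\bar gh$, and $g\mapsto\bar g$ is an isomorphism that restricts to the identity on $\Gamma$.

Passing to a finite cover and a lift of an iterate changes neither the map $h\colon\mt\to\mt$ nor the existence of principal periodic points. We will do this freely.

\subsection{Skew flows}
Until the end of \S\ref{s.twist}, the flow $\Phi$ is skew $\R$-covered and $G$ preserves its transverse orientations. We use the following description \cite{Barbot,Fenley}. The orbit space is
\[
\{(u,s)\in\R^2: u<s<u+1\},
\]
where $u$ labels weak unstable leaves and $s$ labels weak stable leaves. The group $G$ acts diagonally, by increasing homeomorphisms of $\R$ that commute with integer translations. The action of $\Gamma$ on $\R$ is minimal, with cyclic point stabilizers. A nontrivial element of $\Gamma$ that has fixed points has exactly two of them modulo $\ZZ$, one attracting and one repelling.

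We write $\Fix(g)$ for the fixed set of $g\in G$ \emph{in $\R$}, and $\tau(g)$ for its translation number. Recall that $|g(s)-s-\tau(g)|\le1$, that $\tau$ is invariant under conjugacy and additive on commuting elements, and that $\tau(g)=0$ exactly when $\Fix(g)\ne\emptyset$. For a subgroup $H\subset\Gamma$, let $\Lambda(H)$ be the union of the fixed sets of its nontrivial elements.

\begin{lemma}\label{l.algebra}
\begin{enumerate}
\item If $g\in G$ commutes with $\gamma\in\Gamma\smallsetminus\{1\}$ and $\Fix(\gamma)\neq\emptyset$, then $\tau(g)\in\ZZ$, and $g$ acts on $\Fix(\gamma)$ as translation by $\tau(g)$.
\item If $H\subset\Gamma$ is not virtually abelian, then it contains two elements whose fixed sets are nonempty and disjoint, and $\Lambda(H)$ has no isolated points.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $g$ permutes $\Fix(\gamma)$ preserving both the order and the type of the fixed points, so it acts there as an integer translation.

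For (2), H\"older's theorem gives $\gamma\in H\smallsetminus\{1\}$ with fixed points. For any such $\gamma$, the stabilizer of $\Fix(\gamma)$ in $\Gamma$ is cyclic-by-cyclic, hence virtually abelian. So some conjugate $\gamma'$ of $\gamma$ in $H$ has a different fixed set. The two fixed sets are disjoint because point stabilizers are cyclic. The sets $\gamma^n\Fix(\gamma')$, $n\in\ZZ$, accumulate on every point of $\Fix(\gamma)$.
\end{proof}

By (1) and minimality, an element of $G$ that commutes with all of $\Gamma$ acts on $\R$ as an integer translation.

\subsection{Merging}
Let $o$ be an orbit in the weak unstable leaf of $x$. Let $d_\Phi(x,o)$ be the length of the strong unstable arc of $\Phi$ from $x$ to $o$. This is a continuous function. In an adapted metric, $d_\Phi(\Phi_tx,o)$ increases in $t$ at a uniform exponential rate when $x\notin o$. Since $\{(x,y):u(x)=u(y)\}$ is closed in $\mt\times\mt$, cocompactness gives:
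\begin{equation}\label{e.proper}
\text{a bound on $d(x,o)$ implies a bound on $d_\Phi(x,o)$.}
\end{equation}

Let $d_f(x,o)\in[0,\infty]$ be the infimum of the lengths of unstable arcs of $f$ from $h(x)$ to $h(o)$. It vanishes exactly when $h(x)\in h(o)$. We measure it in a metric adapted to $f$, so there is $\lambda>1$ with $d_f(gx,go)\ge\lambda^nd_f(x,o)$ for all $g$ of degree $n\ge0$.

The image of a weak unstable leaf is subfoliated by unstable leaves, which are uniformly transverse to the center curves. Since $h$ is uniformly continuous, $d_f(x,o)$ is small whenever $d_\Phi(x,o)$ is. Fix $\delta>0$ such that $d_\Phi\le\delta$ implies $d_f\le1$. We obtain:

\begin{lemma}\label{l.merge}
If $g$ has degree $n\ge0$ and $d_\Phi(gx,go)\le\delta$, then $d_f(x,o)\le\lambda^{-n}$. If this holds for elements of arbitrarily large degree, then $h(x)\in h(o)$.\qed
\end{lemma}

For $x$ in the weak unstable leaf labeled $u$, define
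\[
J(x)=\{s\in(u,u+1): h(x)\in h(u,s)\}.
\]
This set is compact because $h$ is proper, and it is an interval by \ref{C3}.

\begin{lemma}\label{l.injective}
If $h$ is injective on every weak leaf, then $h$ is a homeomorphism and $f$ is dynamically coherent. If $f$ is chain transitive and dynamically coherent, then $h$ is injective.
\end{lemma}

\begin{proof}
Suppose that $h$ is injective on weak leaves, and that $h(x)=h(y)=p$ for two nearby points $x,y$. Let $o$ be the intersection of the weak unstable leaf of $x$ with the weak stable leaf of $y$. A short arc of $h(o)$ joins the local unstable leaf of $p$ to its local stable leaf. This forms a small triangle with sides tangent to $E^u$, $E^c$ and $E^s$. These directions are independent and nearly constant, so the triangle is a point and $p\in h(o)$. The point of $o$ that maps to $p$ must equal both $x$ and $y$.

Thus $h$ is a proper local homeomorphism of $\mt$, hence a homeomorphism. It carries the weak foliations to invariant foliations tangent to $E^{cs}$ and $E^{cu}$.

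Now let $f$ be chain transitive and coherent. By Theorem~\ref{t.FP}, the images of the weak leaves are leaves of true foliations, so any two curves $h(o),h(o')$ are equal or disjoint. If $o\ne o'$ lie in one weak unstable leaf, then $d_\Phi(\cdot,o')$ is unbounded on $o$, so \eqref{e.proper} rules out $h(o)=h(o')$. Weak stable leaves are symmetric, and the first statement applies.
\end{proof}

\section{Growth of center arcs}\label{s.growth}

Let $|\sigma|$ be the duration of an orbit segment $\sigma$, and let $b$ be a lift of $\beta$. We say that $\beta$ has \emph{subexponential growth} if $\sup\{|b^n\sigma|:|\sigma|\le1\}=O(\theta^n)$ for every $\theta>1$.

\subsection{Coherence forces slow growth}

\begin{proposition}\label{p.subexp}
If $h$ is injective, then $\beta$ has subexponential growth.
\end{proposition}

\begin{proof}
For a pair $\omega=(o,o')$ of distinct orbits in one weak unstable leaf, let $x(\omega)$ be the point of $o$ with $d_\Phi(x(\omega),o')=\delta$. The map $\omega\mapsto x(\omega)$ is an equivariant double cover of $\mt$, so $\Gamma$ acts cocompactly on the space of pairs. The flow time between $b\,x(\omega)$ and $x(b\omega)$ is a continuous $\Gamma$-invariant function of $\omega$, so it is bounded by some $C\geq 1$. Set
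\[
L(n)=\sup\{|b^n\sigma|:|\sigma|\le C\}.
\]

Fix $D>0$ and let $y=\Phi_{-D}\,x(\omega)$. The function $\omega\mapsto d(h(y),h(o'))$ is lower semicontinuous and $\Gamma$-invariant. It is positive because $h$ is injective, so it has a positive lower bound. By Lemma~\ref{l.merge}, there is $N=N(D)$ such that $d_\Phi(b^Ny,b^No')>\delta$ for every $\omega$. That is, $b^Ny$ lies ahead of $x(b^N\omega)$.

Consider the points $z_k=b^{-k}x(b^k\omega)$ of $o$. We have $z_0=x(\omega)$, and $z_N$ lies behind $y$. So the segments $\sigma_k$ between $z_{k-1}$ and $z_k$, for $1\le k\le N$, cover $[y,x(\omega)]$. They satisfy $|b^k\sigma_k|\le C$. Every segment of duration at most $D$ is covered in this way.

Apply this to $b^m\sigma$, where $|\sigma|\le C$, with $D=L(m)$. We get
\[
L(n)\le\sum_{k=1}^{N}L(n-m-k)\qquad\text{for all }n\ge m+N.
\]
Given $\theta>1$, choose $m$ with $\sum_{j>m}\theta^{-j}\le1$. Choose $K$ with $L(n)\le K\theta^n$ for $0\le n<m+N$. By induction, the same bound holds for all $n$.
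\end{proof}

\subsection{Translations and hyperbolic pieces}\label{ss.hyp}

\begin{proposition}\label{p.hyp}
Suppose that $M$ has a hyperbolic piece, and that a lift $b$ of $\beta$ commutes with $\Gamma$ and translates $\R$ by $k\ne0$. Then $\beta$ does not have subexponential growth.
\end{proposition}

\begin{proof}
Let $H$ be the fundamental group of the piece, and $\Omega\subset\mt$ the corresponding lift. Up to an equivariant bi-Lipschitz map, $\Omega$ is the complement in $\HH^3$ of a family of disjoint open horoballs, which is empty if $M$ is hyperbolic. Let $d_\Omega$ be its path metric. The boundary planes of $\Omega$ are undistorted in $\mt$, since $M$ carries a nonpositively curved metric \cite{Leeb}. The letter $C$ will denote constants that do not depend on $n$.

\smallskip\noindent\textbf{Step 1.} \emph{Some loxodromic $\gamma\in H$ preserves an orbit $o$.}
By Lemma~\ref{l.algebra}, there are $\gamma_1,\gamma_2\in H$ with disjoint nonempty fixed sets, and they do not commute. Take $a_1\in\Fix(\gamma_1)$ and $a_2\in\Fix(\gamma_2)$ with $a_1<a_2$ and no fixed point of either element in between. After taking inverses, both elements move $(a_1,a_2)$ to the right. For $j>0$ the function $\gamma_1^j-\gamma_2^j$ changes sign on $[a_1,a_2]$, so $\gamma_2^{-j}\gamma_1^j$ has a fixed point.

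If neither $\gamma_i$ is loxodromic, they are parabolics with different fixed points in $\partial\HH^3$, and then $\gamma_2^{-j}\gamma_1^j$ is loxodromic for large $j$. Finally, any element of $\Gamma$ with a fixed point in $\R$ preserves an orbit.

\smallskip\noindent\textbf{Step 2.} \emph{If $x,y\in\Omega$ are joined by a path of length $\ell$ in $\Omega$, then every point of $[x,y]\cap\Omega$ is within $d_\Omega$-distance $C\log(2+\ell)$ of the path.} Here $[x,y]$ is the geodesic of $\HH^3$.

A geodesic passing through a point of depth at most $1$ in a horoball leaves the horoball, in one direction, within bounded length. Also, a bound on the hyperbolic distance between two points of $\Omega$ bounds their $d_\Omega$-distance, by cocompactness. Hence:
\begin{equation}\label{e.thick}
\text{if $x,y,p\in\Omega$ and $d_{\HH^3}(p,[x,y])\le1$, then $d_\Omega(p,[x,y]\cap\Omega)\le C$.}
\end{equation}
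Let $z$ be the midpoint of the path. Hyperbolic triangles are $1$-thin, so by \eqref{e.thick} each point of $[x,y]\cap\Omega$ is within $d_\Omega$-distance $C$ of $([x,z]\cup[z,y])\cap\Omega$. Repeat this until the subpaths have length at most $1$.

\smallskip\noindent\textbf{Step 3.} \emph{The period $\ell_n$ of $\gamma$ on $b^no$ grows exponentially.}
Regard the coordinate $s$ as a function on $\mt$. Since $\Gamma$ is cocompact and commutes with integer translations, $|s(x)-s(y)|\le Cd(x,y)+C$. On each boundary plane of $\Omega$, the function $s$ is within $C$ of an affine function, because $\tau$ is a homomorphism on the stabilizer of the plane.

The orbit $b^no$ is $\gamma$-invariant. It meets $\Omega$, because $\gamma$ preserves no component of $\mt\smallsetminus\Omega$. Replace each of its excursions out of $\Omega$ by the straight segment, in a boundary plane, with the same endpoints. This gives a $\gamma$-invariant curve $c_n\subset\Omega$, of length at most $C\ell_n$ per period, on which $|s-nk|\le C$.

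Fix a point $x_0\in\Omega$ on the axis of $\gamma$. There is $m$ such that every geodesic $[x,\gamma^mx]$ passes within distance $1$ of some $\gamma^jx_0$. Take $x\in c_n$. By \eqref{e.thick} and Step 2, some $\gamma^jx_0$ is within distance $C\log(2+\ell_n)$ of $c_n$. But $s(\gamma^jx_0)$ is bounded independently of $j$, since $\tau(\gamma)=0$. Therefore $n|k|\le C\log(2+\ell_n)$.
\end{proof}

\section{Multitwists and dynamical coherence}\label{s.twist}

\subsection{Principal lifts}
Call $g\in G$ \emph{principal} if it has positive degree, $\Fix(g)\neq\emptyset$, and its centralizer $\Gamma_g$ in $\Gamma$ is not virtually abelian. By Lemma~\ref{l.algebra}, $\Lambda(\Gamma_g)\subset\Fix(g)$.

\begin{lemma}\label{l.periodic}
The map $f$ has a principal periodic point if and only if some principal lift fixes a point of $\mt$.
\end{lemma}

\begin{proof}
If $g$ fixes $x$, then $\bar g$ fixes $h(x)$ and commutes with $\Gamma_g$. Conversely, if $\bar g$ fixes $p$, then $g$ preserves the compact set $h^{-1}(p)$, which meets each orbit at most once. The point of this set that minimizes $(s,u)$ lexicographically is fixed by $g$.
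\end{proof}

\begin{definition}
Let $\cG$ be the set of principal lifts of degree one, and call two distinct elements of $\cG$ \emph{adjacent} if they commute. We call $\beta$ a \emph{multitwist} if the resulting graph is nonempty and connected, and every principal lift is a power of an element of $\cG$.
\end{definition}

The goal of this section is the following result, which needs no transitivity assumption on $f$.

\begin{theorem}\label{t.twist}
If $\beta$ is a multitwist, then $h$ is injective if and only if $f$ has no principal periodic point.
\end{theorem}

Assume from now on that $\beta$ is a multitwist. The set $\bigcup_{g\in\cG}\Lambda(\Gamma_g)$ is $\Gamma$-invariant, hence dense in $\R$. A \emph{gap} of $g$ is a component of $\R\smallsetminus\Fix(g)$.

\begin{lemma}\label{l.tiling}
For $g\in\cG$, the set $\Fix(g)$ has no isolated points. Each $g'$ adjacent to $g$ has fixed points in exactly one gap of $g$ modulo $\ZZ$, and every gap arises in this way.
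\end{lemma}

\begin{proof}
We work in $\R/\ZZ$. Let $g,g'$ be adjacent. The element $\gamma=g^{-1}g'\in\Gamma\smallsetminus\{1\}$ commutes with both and has $\tau(\gamma)=0$. Its two fixed points belong to $\Lambda(\Gamma_g)$ and to $\Lambda(\Gamma_{g'})$, and they cut the circle into two open arcs.

If $g$ fixes a point $y$ in one of these arcs, then $(g')^ny=\gamma^ny$ tends to the two endpoints as $n\to\pm\infty$. So $g'$ fixes no point of that arc. Both fixed sets are infinite, so they lie in opposite closed arcs. The open arc meeting $\Fix(g')$ is a gap of $g$, and the other one is a gap of $g'$.

Now let $g=g_0,g_1,\dots,g_m$ be a shortest path in $\cG$. Put $\gamma_i=g_{i-1}^{-1}g_i$, and let $A_i$ be the closed arc bounded by $\Fix(\gamma_i)$ that contains $\Fix(g_i)$. The complement of $A_i$ and the interior of $A_{i+1}$ are both gaps of $g_i$. If they were equal, then $\gamma_i$ and $\gamma_{i+1}$ would lie in a cyclic group. Then $g_{i-1}$ and $g_{i+1}$ would commute, and the path would not be shortest. So the two gaps are disjoint, which means that $A_{i+1}\subset A_i$. Hence $\Fix(g_m)\subset A_1$.

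Thus each point of the dense set $\bigcup_{g''\in\cG}\Lambda(\Gamma_{g''})$ lies either in $\Lambda(\Gamma_g)$ or in the closure of a gap coming from an adjacent element. It follows that there are no other gaps. Since the endpoints of these gaps are in $\Lambda(\Gamma_g)$, it also follows that $\Lambda(\Gamma_g)$ is dense in $\Fix(g)$. Now apply Lemma~\ref{l.algebra}(2).
\end{proof}

\subsection{Fixed points force merging}

\begin{lemma}\label{l.repel}
Suppose that $g\in G$ has positive degree and fixes $x\in\mt$. Write $J(x)=[s_-,s_+]$. Then $g(s)>s$ for all $s$ slightly larger than $s_+$, and $g(s)<s$ for all $s$ slightly smaller than $s_-$.
\end{lemma}

\begin{proof}
The interval $J(x)$ is $g$-invariant. So $g$ fixes the point $x_+$ of the orbit $(u,s_+)$ with $h(x_+)=h(x)$. Let $s>s_+$ satisfy $d_\Phi(x_+,(u,s))\le\delta$. If $g(s)\le s$, then $g^n(s)\in(s_+,s]$, and so $d_\Phi(g^nx_+,g^n(u,s))\le\delta$ for all $n\geq 0$. Lemma~\ref{l.merge} gives $s\in J(x)$, a contradiction. The other end is symmetric.
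\end{proof}

Suppose that $h$ is injective and that a principal lift $g$ fixes a point $x$. Then $J(x)$ is a single point, which is isolated in $\Fix(g)$. But $g$ has the same fixed set as an element of $\cG$, so this contradicts Lemma~\ref{l.tiling}. This proves one direction of Theorem~\ref{t.twist}. Lemma~\ref{l.repel} also gives:

\begin{corollary}\label{c.sign}
If each $g\in\cG$ moves all of its gaps in the same direction, then $f$ has no principal periodic point.\qed
\end{corollary}

\subsection{Propagation of merging}
For the other direction, assume that no element of $\cG$ fixes a point of $\mt$. We show that $h$ is injective on weak unstable leaves. The same argument for $f^{-1}$ and the reversed flow treats weak stable leaves, and Lemma~\ref{l.injective} then completes the proof of Theorem~\ref{t.twist}.

Suppose that $J=J(x_0)\subset(u,u+1)$ is not a point, and let $p=h(x_0)$. Say that $g\in\cG$ is \emph{absorbed} if
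\[
\Fix(g)\cap(u,u+1)\subset J.
\]

\begin{claim}\label{c.absorb}
Let $g\in\cG$, and let $a<a'$ be points of $J\cap\Fix(g)$. If the closure of the $g$-orbit of $u$ is contained in $(a'-1,a)$, then $g$ is absorbed.
\end{claim}

\begin{proof}
The points $u_n=g^n(u)$ converge monotonically to a fixed point $u_\infty\in(a'-1,a)$. Choose $x$ on the orbit $(u,a)$ and $x'$ on $(u,a')$ with $h(x)=h(x')=p$. Choose points $z_n$ on $(u_n,a)$ converging to a point $z_\infty$ on $(u_\infty,a)$, and write
\[
g^nx=\Phi_{t_n}(z_n).
\]

Since $h(g^nx)=h(g^nx')$, the points $g^nx$ and $g^nx'$ stay a bounded distance apart. By \eqref{e.proper}, $d_\Phi(g^nx,(u_n,a'))$ is bounded. On the other hand, $d_\Phi(z_n,(u_n,a'))$ has a positive limit. So $t_n$ is bounded above.

Suppose that $t=\limsup t_n$ is finite. Then $z=\Phi_t(z_\infty)$ is the last accumulation point of the sequence $g^nx$ along the orbit $(u_\infty,a)$. The set of accumulation points is $g$-invariant, and $g$ preserves the orientation of this orbit. So $g(z)=z$, contrary to our assumption. Hence $t_n\to-\infty$.

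Let $s\in\Fix(g)\cap(u,u+1)$, so that $u_\infty\le s\le u_\infty+1$. If both inequalities are strict, then $d_\Phi(z_n,(u_n,s))$ is bounded. Therefore $d_\Phi(g^nx,g^n(u,s))\to0$, and $s\in J$ by Lemma~\ref{l.merge}.

If $s=u_\infty$, then $g$ has no fixed point in $[u,s)$. By Lemma~\ref{l.tiling}, $s$ is a limit of fixed points from the right. These lie in the closed set $J$ by the previous case, so $s\in J$. The case $s=u_\infty+1$ is symmetric.
\end{proof}

\begin{claim}
Every $g\in\cG$ is absorbed.
\end{claim}

\begin{proof}
By density, the interior of $J$ meets $\Fix(g)$ for some $g\in\cG$. So $J\cap\Fix(g)$ contains four points $a_0<a<a'<a_1$. The point $u$ lies in the $g$-invariant interval $[a_1-1,a_0]\subset(a'-1,a)$. By Claim~\ref{c.absorb}, $g$ is absorbed.

It remains to show that if $g$ is absorbed and $g'$ is adjacent to $g$, then $g'$ is absorbed. First, $u\notin\Fix(g)$. Otherwise $\Fix(g)$ would accumulate on $u$ from the right or on $u+1$ from the left, whereas $J$ is compact in $(u,u+1)$.

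So $\gamma=g^{-1}g'$ does not fix $u$, and it has exactly two fixed points $a<a'$ in $(u,u+1)$. They lie in $\Fix(g)$, hence in $J$, and they also lie in $\Fix(g')$.

If $\Fix(g')$ misses $(a'-1,a)$, then $\Fix(g')\cap(u,u+1)\subset[a,a']\subset J$. Otherwise the $\gamma$-invariant set $\Fix(g')$ accumulates on both ends of $(a'-1,a)$ from inside. It then has points on both sides of $u$ in this interval, and Claim~\ref{c.absorb} applies to $g'$.
\end{proof}

It follows that $J$ is dense in $(u,u+1)$. This contradicts the compactness of $J$, and proves Theorem~\ref{t.twist}.\qed

\section{Proofs of Theorems~\ref{t.A} and \ref{t.B}}\label{s.proofs}

In both proofs, $(\Phi,\beta,h)$ is given by Theorem~\ref{t.FP}.

\subsection{The homotopy class of the identity}

\begin{proof}[Proof of Theorem~\ref{t.A}]
We use two facts from \cite[\S7]{BFFP2}. If an iterate of $f$ is a discretized Anosov flow, then $f$ is coherent. Such an iterate exists whenever a lift of an iterate commutes with $\Gamma$ and fixes every center leaf. So assume that no iterate is a discretized Anosov flow. By Theorem~\ref{t.source}, $M$ is not Seifert fibered.

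By \cite[Theorem 1.1]{BG}, if a self orbit equivalence of a transitive Anosov flow is homotopic to the identity, then either it preserves every orbit or the flow is skew. The first case is excluded, so $\Phi$ is skew. After taking an iterate, the lift $b$ of $\beta$ that commutes with $\Gamma$ translates $\R$ by an integer $k\ne0$. In particular, $\Gamma$ preserves the orientation of $\R$.

By Lemma~\ref{l.injective}, $f$ is coherent if and only if $h$ is injective. If $M$ has a hyperbolic piece, Propositions~\ref{p.subexp} and \ref{p.hyp} show that $h$ is not injective.

Otherwise $M$ is a graph manifold. By Theorem~\ref{t.twist}, it suffices to show that $\beta$ becomes a multitwist after passing to a cover and an iterate. We may assume that each piece is the product of a circle with an orientable surface of negative Euler characteristic. For a vertex $v$ of the JSJ tree, let $\Gamma_v$ be its stabilizer and $\zeta_v$ its fiber. The nontrivial elements of $\Gamma$ whose centralizer is not virtually abelian are the $\zeta_v^j$ with $j\neq0$, and their centralizer is $\Gamma_v$ (see \cite{AFW} for these facts).

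By Lemma~\ref{l.algebra}, $m_v=\tau(\zeta_v)$ is an integer. It is nonzero, since otherwise $\zeta_v$ would fix the non-discrete set $\Lambda(\Gamma_v)$. Take an iterate so that every $m_v$ divides $k$, and set
\[
g_v=b\,\zeta_v^{-k/m_v}.
\]
These lifts are principal. A principal lift of degree $n$ has the form $b^n\zeta_v^j$ and has translation number zero, so it equals $g_v^n$. Finally, for $v\neq v'$, the lifts $g_v$ and $g_{v'}$ commute exactly when $v$ and $v'$ are neighbors. So the graph $\cG$ is the JSJ tree, and $\beta$ is a multitwist.
\end{proof}

\begin{corollary}\label{c.two}
Suppose that the JSJ decomposition of $M$ consists of two pieces glued along one torus, each the product of a circle with an orientable surface. Then every chain transitive partially hyperbolic diffeomorphism of $M$ homotopic to the identity is dynamically coherent.
\end{corollary}

\begin{proof}
We may assume that no iterate is a discretized Anosov flow. No cover is needed in the proof above. The group $\Gamma_v$ commutes with $g_v$, preserves the orientation of $\R$, and acts transitively on the neighbors of $v$. By Lemma~\ref{l.tiling}, it acts transitively on the gaps of $g_v$ modulo $\ZZ$. So Corollary~\ref{c.sign} applies.
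\end{proof}

\subsection{Seifert manifolds}

\begin{proof}[Proof of Theorem~\ref{t.B}]
Pass to a cover that is an oriented circle bundle over a closed oriented surface $S$. By \cite{Ghys}, $\Phi$ is orbit equivalent to a finite cover of the geodesic flow of $S$. So $\Phi$ is skew, and coherence is again equivalent to the injectivity of $h$. The group $G$ acts on $\R/\ZZ=\partial\pi_1(S)$ by the boundary maps of the induced automorphisms. The fiber $\zeta$ translates $\R$ by an integer $m\ne0$.

If $\psi$ has a pseudo-Anosov component, the hyperbolic length of $\psi^n(\alpha)$ grows exponentially for some closed curve $\alpha$. A closed orbit that projects to a multiple of $\alpha$ then grows exponentially under $\beta$. By Proposition~\ref{p.subexp}, $h$ is not injective.

Otherwise we may assume that $\psi$ is a product of nonzero powers of Dehn twists along disjoint geodesics. For each complementary region $v$ of their lifts to $\HH^2$, let $\psi_v$ be the lift of $\psi$ that fixes the stabilizer of $v$ elementwise. The lifts belonging to neighboring regions commute.

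We claim that a lift of $\psi^n$ with a noncyclic fixed subgroup is one of the $\psi_v^n$. Indeed, a closed curve invariant under $\psi^n$ does not cross the twisting curves. So each fixed element stabilizes a region, and by Serre's lemma a noncyclic two-generator fixed subgroup stabilizes a single region $v$. The given lift and $\psi_v^n$ differ by an element centralizing this subgroup, so they are equal.

An element of $G$ covering $\psi_v$ has integer translation number. After replacing $\beta$ by $\beta^{|m|}$, we can correct by a power of $\zeta$. We obtain a unique $g_v$ of degree one that covers $\psi_v$ and has $\tau(g_v)=0$.

If two elements of $G$ commute modulo $\langle\zeta\rangle$, then they commute, because $\tau$ is invariant under conjugacy. So the $g_v$ are principal, and those of neighboring regions are adjacent. By the claim, every principal lift is a power of some $g_v$. Thus $\beta$ is a multitwist, and Theorem~\ref{t.twist} gives the equivalence.

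Finally, the gaps of $g_v$ are the arcs cut off by the boundary geodesics of $v$. The direction in which $g_v$ moves a gap is given by the handedness of the corresponding twist. The last statement therefore follows from Corollary~\ref{c.sign}.
\end{proof}

\section{Examples on graph manifolds}\label{s.examples}

\subsection{Two tools}

\begin{lemma}\label{l.plaque}
Suppose that a partially hyperbolic diffeomorphism $f$ preserves a foliation tangent to $E^{cs}$. If the forward orbits of $x$ and $y$ stay sufficiently close, then $y$ lies in the local leaf of $x$.
\end{lemma}

\begin{proof}
Let $y'$ be the point where the local unstable leaf of $y$ meets the local leaf of $x$. By induction, $f^n(y')$ is the corresponding point for $f^n(x)$ and $f^n(y)$. So the unstable arc from $y$ to $y'$ stays short under iteration, and $y=y'$.
\end{proof}

Consider a complete vector field on a Riemannian $3$-manifold, whose time $\pm1$ maps have bounded derivative. Write the derivative of the time one map along an orbit, in arbitrary orthonormal frames. This gives a sequence in $GL_3(\R)^\ZZ$. The closure of the set of these sequences is compact and shift invariant. We call it the \emph{hull} of the vector field.

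A compact shift invariant set of sequences carries a linear cocycle $\mathcal A$. We call the set \emph{split} if $e^{-1/2}\mathcal A$ and $e^{1/2}\mathcal A$ are uniformly hyperbolic, with unstable dimensions $1$ and $2$ respectively. The hull of the geodesic flow in curvature $-1$ is split. We use two standard facts.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} Every compact invariant set in a small neighborhood of a split set is split. In particular, for large $m$, this holds if all of its blocks of length $m$ occur in the split set.
\item\label{S2} (Sacker--Sell \cite{SS}.) A compact invariant set is split if its minimal subsets are split and neither $e^{-1/2}\mathcal A$ nor $e^{1/2}\mathcal A$ has a nonzero bounded orbit.
\end{enumerate}

\subsection{Twisted geodesic flows}
Let $\Sigma$ be a compact oriented hyperbolic surface with geodesic boundary. Attach a funnel to each boundary curve, and choose a sign $\nu=\pm1$ for each funnel. Let $r$ be the distance to $\Sigma$. The rotations of a funnel act isometrically on its unit tangent bundle. Let $K=\partial_\theta$ be the generator of period one that follows the boundary orientation.

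In each funnel, let $A$ be the annulus of unit vectors positively tangent to the circles $r=\mathrm{const}$, for $r_0\le r\le1$. The geodesic through the point $(\theta,r)\in A$ has ideal endpoints $\theta\pm\alpha(r)$, where $\alpha'<0$ and $\alpha(r)\to\infty$ as $r\to0$. So for small $r_0$ there is a function $\sigma$, equal to $0$ near $r_0$ and to $\pm1$ near $1$, with $|\sigma'|<|\alpha'|$. Either sign is possible.

Cut along $A$ and reglue by $\theta\mapsto\theta+\sigma(r)$. This gives an open manifold $N$ with a volume preserving vector field $X$. The rotations and the evolution of $r$ along orbits are unchanged. Each orbit meets $A$ at most once, and orbits that meet $T^1\Sigma$ stay away from $A$. We keep the standard metric outside a small neighborhood of $A$.

The hull of $X$ is split, by \ref{S2}. Indeed, its minimal subsets are those of the geodesic flow. A bounded orbit would have to cross $A$. There it would give a vector transverse to $X$ and annihilated by both $d(\theta-\alpha)$ and $d(\theta+\sigma+\alpha)$. This is impossible, since $2\alpha'+\sigma'\ne0$.

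Let $Z=\nu\chi(r)K$, where $\chi=0$ for $r\le2$ and $\chi=1$ for $r\ge3$. For a large integer $T$, put
\[
\eps=1/T,\qquad Y=X+\eps Z.
\]
The field $Y$ preserves volume, and $r$ evolves along its orbits as it does for $X$. In $\{r\ge3\}$ its flow is the geodesic flow composed with isometries, and on compact sets it converges to $X$ as $\eps\to0$. By \ref{S1}, its hull is split when $T$ is large.

\subsubsection{Closing up}
Let $W$ be much larger than $T$. Replace each funnel by a compact oriented hyperbolic surface with a single geodesic boundary curve that has a collar of width $W$. To obtain one, use \cite{Scott} to embed a wide collar in a closed surface, cut along the geodesic, and cap off the other boundary curve if necessary.

The surgery above then produces a closed manifold $M_W$. Define $f_0\colon M_W\to M_W$ as the time $T$ map of $Y$ on $\{r\le W/2\}$, and as the time $T$ map of $X$ elsewhere. The two definitions agree near $r=W/2$, because $K$ has period one. So $f_0$ is a volume preserving diffeomorphism.

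Along each orbit, $Df_0$ factors into $T$ unit time derivatives. For large $W$, every block of $m$ such factors occurs in the hull of $Y$. By \ref{S1}, $f_0$ is partially hyperbolic.

Each surgered region is a product $\mathbb T^2\times[0,1]$. The fibers at its two ends differ in homology by $\pm[K]$, according to the sign of $\sigma$. So $M_W$ is a graph manifold that is not Seifert fibered. Rotating all fibers by a full turn, and interpolating linearly across these regions, gives an isotopy from the identity to the product of the Dehn twists in the directions $\pm[K]$.

Choose the signs of the functions $\sigma$ so that these directions are $\nu[K]$. Then the time one map of $Z$ is isotopic to the identity. Replacing $X$ by $tX$, for $0\le t\le1$, joins that map to $f_0$. Hence $f_0$ is homotopic to the identity. The homotopy moves each point of $T^1\Sigma$ once around its fiber, and then along the geodesic flow.

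\begin{proof}[Proof of Theorem~\ref{t.C}{\rm(i)}]
Let $\Sigma$ be a one-holed torus, and let $f_1=f_0$. It is coherent by Corollary~\ref{c.two}.

Let $c$ be a closed orbit of $X$ in the interior of $T^1\Sigma$. The map $f_1$ acts on $c$ isometrically. If $f_1^n$ were a discretized Anosov flow, then Lemma~\ref{l.plaque}, applied to $f_1^{\pm n}$, would show that $c$ is a center leaf. The lift of $f_1^n$ that commutes with $\Gamma$ is unique, since $\Gamma$ has trivial center, and it would fix each lift of $c$. But it moves each lift of $c$ by the $n$-th power of a fiber.
\end{proof}

\subsection{A saddle-node}
We now describe a local model for a principal fixed point. Let $\kappa\colon\R\to[0,1]$ be a smooth even function, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$. Write $\rho=x^2+y^2$. On the box $B=\{\rho\le R,\ |z|\le1\}$, consider
\[
V=\kappa(z)\kappa(\rho/R)\,(x\partial_x-y\partial_y)+(z^2+\rho)\,\partial_z .
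\]
This field is vertical near $\partial B$. Its only zero is the origin $O$, where its derivative is $\mathrm{diag}(1,-1,0)$. It is invariant under the reflections in $x$ and in $y$, and is reversed by $(x,y,z)\mapsto(y,x,-z)$.

Every orbit other than $O$ goes from the bottom to the top, from the bottom to $O$ within $\{x=0\}$, or from $O$ to the top within $\{y=0\}$. Let $E$ be the set of points of the top that come from $O$. The two strong unstable separatrices of $O$ reach the top at points $(\pm a,0,1)$, with $a>0$. The segment between these points is contained in $E$, since the separatrices trap its backward orbits.

\begin{lemma}\label{l.transit}
For large $R$, the transit map $(x,y)\mapsto(x',y')$ from the bottom to the top satisfies $\partial x'/\partial x>0$ wherever it is defined.
\end{lemma}

\begin{proof}
Use $z$ as time. Since $|d\rho/dz|\le2$, an orbit that reaches $\{\rho\ge R/4\}$ stays in $\{\rho\ge R/4-4\}$. There the equation for $(x,y)$ has derivative $O(1/R)$, so the derivative of the transit map is close to the identity. On the planes $x=0$ and $y=0$ the variational equation is diagonal, and the claim is clear.

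By symmetry, it remains to treat orbits with $x,y>0$ and $\rho<R/4$. In the coordinates $\xi=x^2-y^2$ and $\eta=2xy$ we have $\rho=\sqrt{\xi^2+\eta^2}$ and
\[
\frac{d\xi}{dz}=\Psi(\rho,z):=\frac{2\kappa(z)\rho}{z^2+\rho},\qquad\frac{d\eta}{dz}=0,\qquad\partial_\rho\Psi\ge0.
\]
The variation $\partial_x$ at the bottom has $\delta\xi>0$ and $\delta\eta>0$. Along the orbit $\delta\eta$ is constant, and
\[
\frac{d}{dz}\delta\xi=\frac{\partial_\rho\Psi}{\rho}\,(\xi\,\delta\xi+\eta\,\delta\eta).
\]
The inhomogeneous term is nonnegative, so $\delta\xi$ stays positive. Hence $\delta x=(x\,\delta\xi+y\,\delta\eta)/(2\rho)$ is positive at the top.
\end{proof}

\subsubsection{Inserting the box}
Let $\Sigma$ be a pair of pants, with both signs $\nu$ occurring. Fix a closed orbit $c$ in the interior of $T^1\Sigma$, and work in the universal cover $\wt N$. The lifted funnels correspond to the complementary arcs of the limit set of $\wt\Sigma$, and $Z$ pushes each arc in the direction given by its sign.

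Choose a vector over the interior of $\wt\Sigma$, not on a lift of $c$, whose two ideal endpoints are accumulated by the limit set from both sides. Near it, take coordinates in which $x$ depends only on the forward endpoint, $y$ depends only on the backward endpoint, and $X$ is a positive multiple of $\partial_z$.

Arcs of both signs accumulate on each endpoint from each side. So, after an affine change in each coordinate, we can arrange the following:
\begin{itemize}
\item $B$ lies over the interior of $\wt\Sigma$ and misses all lifts of $c$;
\item $x=a$ lies in an arc where $Z$ increases $x$, and $x=-a$ in an arc where $Z$ decreases $x$;
\item the same holds for $y$ and $-Z$.
\end{itemize}
Inside $B$, replace $X$ by a positive multiple of $V$ that equals $X$ near $\partial B$ and $V$ near $O$. Adding $\eps Z$ gives a vector field $Y'$ on $\wt N$, which equals $Y$ outside $B$. An orbit that leaves $B$ is a geodesic as long as it is over $\wt\Sigma$, and once it leaves $\wt\Sigma$ it does not come back. So it never returns to $B$.

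\begin{proposition}\label{p.split}
For small $\eps$, the hull of $Y'$ is split.
\end{proposition}

\begin{proof}
Each sequence in the hull either belongs to the hull of $Y$ or comes from an orbit that meets $B$. The minimal subsets lie in the hull of $Y$ or come from $O$, so they are split. By \ref{S2} and the time reversing symmetry, it suffices to show that $e^{-t/2}DY'_t$ has no nonzero bounded orbit over a nonconstant orbit meeting $B$. Below, boundedness refers to this cocycle.

The half orbits entering and leaving $B$ avoid $A$. Along them, the unit time derivatives are within $O(\eps)$ of those of the geodesic flow. So at the bottom, the vectors bounded in the past form a line within $O(\eps)$ of the strong unstable direction of $X$. That direction has $dy=0$ and $dx\ne0$. At the top, the vectors bounded in the future form a plane $P_\eps$, which converges uniformly to $\ker dx$ as $\eps\to0$.

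Along an orbit that converges to $O$, the component $dx$ satisfies a scalar linear equation whose rate tends to $1$. So such an orbit carries no bounded vector when $\eps$ is small.

Every other orbit passes through a point $p$ of the top. The vectors at $p$ that are bounded in the past form a line $L_\eps(p)$. If $p\in E$, this line does not depend on $\eps$ and is tangent to $\{y=0\}$. If $p\notin E$, it is transported from the bottom. Orient $L_\eps(p)$ by requiring $dx>0$ near $O$ in the first case, and at the bottom in the second. By Lemma~\ref{l.transit}, $dx>0$ on $L_0(p)$ when $p\notin E$.

Suppose that there are $\eps_n\to0$, $p_n\to p$, and positively oriented unit vectors
\[
v_n\in L_{\eps_n}(p_n)\cap P_{\eps_n}(p_n),\qquad v_n\to v.
\]
Then $dx(v)=0$, so $p\in E$.

Near $O$, a cone about $\partial_x$ is forward invariant, and the flow contracts angles in it exponentially. If $p_n\notin E$, the orbit of $p_n$ spends a bounded time reaching this neighborhood, a time tending to infinity inside it, and a bounded time reaching the top. Its entry points accumulate on orbits converging to $O$. Along those orbits, vectors with $dx>0$ enter the cone. This has two consequences:
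\begin{enumerate}
\item $L_{\eps_n}(p_n)$ and $L_0(p_n)$ converge to $L_0(p)$ as oriented lines;
\item the angle between $L_{\eps_n}(p_n)$ and $L_0(p_n)$ is $o(\eps_n)$, since it is $O(\eps_n)$ at the bottom.
\end{enumerate}
Both statements also hold when $p_n\in E$. The argument for (1) shows that $L_0$ is continuous at every point of $E$, so $dx\ge0$ on $L_0$ over the whole top. By (2),
\begin{equation}\label{e.sign}
dx(v_n)\ge-o(\eps_n).
\end{equation}

The vector $v\in L_0(p)$ has $dx=dy=0$, so it is parallel to the flow. The orbit of $p$ therefore converges exponentially to $O$ in the past, and it is a strong unstable separatrix. Say $p=(a,0,1)$. Then $v$ is a positive multiple of $X$.

Fix a time $t_0$ at which the orbits starting near $p$ are moving outward in $\{r>3\}$. From then on the flow is the geodesic flow composed with isometries. So near $p$ we have $P_\eps=\ker\omega_\eps$, where $\omega_\eps=(Y_{t_0})^*dx$ and $x$ still denotes the forward endpoint. The form $\omega_\eps$ is smooth in $\eps$, and $\omega_0=dx$. Since $X=Y$ near $p$,
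\[
\omega_\eps(X)=dx(Y)\circ Y_{t_0}=\eps\,dx(Z)\circ Y_{t_0}.
\]
By our choice of the arc containing $x=a$, the number $\mu=\partial_\eps\omega_\eps(v)|_{\eps=0}$ is positive. With \eqref{e.sign}, this gives
\[
\omega_{\eps_n}(v_n)=dx(v_n)+\eps_n(\mu+o(1))>0
\]
for large $n$, a contradiction. At $(-a,0,1)$, both $v$ and $dx(Z)$ change sign, and the same contradiction follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.C}{\rm(ii)}]
Fix $\eps=1/T$ as in Proposition~\ref{p.split}, and then take $W$ large. The group $\pi_1(M_W)$ is residually finite (see \cite{AFW}). So there is a finite regular cover $\hat M$ of $M_W$ in which the $W/4$-neighborhood of $B\subset\wt N$ embeds.

Choose the lift of $f_0$ that is the time $T$ map of $Y$ on the component of the preimage of $\{r\le W/2\}$ containing $B$. Define $f$ by replacing $Y$ with $Y'$ in this one box. For large $W$, every block of $m$ unit time factors of $Df$ occurs in the hull of $Y'$. By \ref{S1}, $f$ is partially hyperbolic.

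The map $f$ is homotopic to a lift of $f_0$, hence to a deck transformation of $\hat M$. So some iterate $f_2$ of $f$ is homotopic to the identity. It fixes $O$, and it acts trivially on the fundamental group of the Seifert piece containing $O$. Thus $O$ is principal.

The interval $-a<x<a$ meets the limit set, so it contains two distinct forward endpoints $x_1,x_2$ of lifts of $c$. Let $o_i$ be the orbit through $(x_i,0,1)$. In the past it converges to $O$ within $\{y=0\}$. In the future it is a geodesic ray over $\Sigma$ asymptotic to $c$. In $N$ this ray meets the projection of $B$ only during a bounded time. So for large $W$ it never returns to $B$ in $\hat M$. On $o_i$ the map $f_2$ is a time map of a bounded vector field, so sufficiently short arcs of $o_i$ stay short under forward iteration.

Suppose that $f_2$ preserves a foliation tangent to $E^{cs}$. By Lemma~\ref{l.plaque}, each $o_i$ is locally contained in a leaf. The backward tails of $o_1$ and $o_2$ therefore both lie in the plaque through $O$. Since $E^{cs}(O)$ is spanned by $\partial_y$ and $\partial_z$, this plaque is a graph over the $(y,z)$-plane near $O$. But the two tails are disjoint, lie in $\{y=0\}$, and attain every small positive value of $z$. This is a contradiction, so $f_2$ is not dynamically coherent.
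\end{proof}

\end{document}
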